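\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\bb}{\widehat{b}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Sharp energy estimates for stable solutions]{Sharp energy estimates up to the boundary for stable solutions in high dimensions}
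\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the integrability of the gradient of stable solutions to $-Lu=f(u)$, where $L$ is uniformly elliptic with Lipschitz leading coefficients and $f$ is nonnegative and nondecreasing. We bound $\|\nabla u\|_{L^q}$ by $\|u\|_{L^1}$ in the optimal range $q<2n/(n-2-2\sqrt{n-1})$, in the interior for $n\geq26$ and up to the boundary for all sufficiently large $n$. For general $f$, this range was known only for radial solutions. In the other dimensions we obtain explicit boundary exponents, such as every $q<4$ for $n\leq18$ and every $q<2n/(n-2-2\sqrt{n-3})$ for $n\geq25$. The estimates hold in $C^{1,1}$ domains, with no convexity assumption on $f$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$ be a bounded domain and let $f\in C^1(\R)$. This article concerns the problem
\begin{equation}\label{pb}
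\left\{\begin{array}{cl}-Lu=f(u)&\text{in }\Omega\\ u=0&\text{on }\partial\Omega,\end{array}\right.
\qquad L=a_{ij}(x)\partial_{ij}+b_i(x)\partial_i ,
\end{equation}
with $L$ uniformly elliptic. A solution is \emph{stable} when $-L-f'(u)$ has nonnegative principal Dirichlet eigenvalue.

Our goal is to find the exponents $q$ for which stable solutions satisfy $\|\nabla u\|_{L^q}\leq C\|u\|_{L^1}$ with $C$ independent of $f$. Cabr\'e, Figalli, Ros-Oton, and Serra~\cite{CFRS} proved such a bound for some $q>2$, for the Laplacian in $C^3$ domains. Erneta~\cite{E1,E2} extended it to Lipschitz coefficients. The main theorem of~\cite{E2} is the estimate in half-balls for nonnegative nondecreasing $f$, where the range obtained is $q<2+\frac{4}{3n-2}$. For convex $f$ it extends to $C^{1,1}$ domains~\cite{E3}.

The question comes from the Gelfand problem, in which $f$ is replaced by $\lambda f$ and the stable solutions $u_\lambda$ increase to a possibly unbounded \emph{extremal solution}. Brezis and V\'azquez~\cite{BV} asked whether this limit has finite energy, and~\cite{CFRS} showed that it does. The radial case suggests that much more is true. Set
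\[
q_n(\sigma):=\frac{2n}{n-2-2\sigma},\qquad q_n^\star:=q_n(\sqrt{n-1})\quad(n\geq7).
\]
For the Laplacian and $f\geq0$, the gradient of a radial stable solution lies in $L^q$ for all $q<q_n^\star$, by the work of Cabr\'e and Capella~\cite{CC} and Villegas~\cite{V}. Without symmetry and for $n\geq10$, the corresponding scaling has been reached in Morrey spaces~\cite{CFRS,PZZ}, but such bounds control only one ball at a time. The best Lebesgue exponents we know of are due to Huang, Zhou, and Zou~\cite{HZZ}. They hold in the interior, for the Laplacian, and allow sign-changing $f$. For $n\geq10$ they are $q=2+4/(n-2-2\sqrt{n-1})$. Thus the known gain over $q=2$ is of order $1/n$, whereas $q_n^\star-2\sim4/\sqrt n$.

Here we reach the full range $q<q_n^\star$ in high dimensions, and we improve the exponent of~\cite{E2} in every dimension $n\geq2$.

\subsection{Main results}
We assume that $A=(a_{ij})$ is symmetric and that
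\begin{equation}\label{coeff}
0<c_0I\leq A(x)\leq C_0I,\qquad a_{ij}\in C^{0,1}(\overline\Omega),\qquad b_i\in L^\infty(\Omega).
\end{equation}
Then $Lu=\div(A\nabla u)+\bb\cdot\nabla u$ with $\bb_i=b_i-\partial_ka_{ki}$. Solutions are strong solutions, $u\in C^0(\overline\Omega)\cap W^{2,n}_{\rm loc}(\Omega)$. Stability means that $L\varphi+f'(u)\varphi\leq0$ a.e.\ for some positive $\varphi\in W^{2,n}_{\rm loc}(\Omega)$.

We write $B_r^+=B_r\cap\{x_n>0\}$ and $\partial^0B_r^+=B_r\cap\{x_n=0\}$. In the local results $n\geq2$, $\Omega$ is $B_1$ or $B_1^+$, $\Omega_r:=\Omega\cap B_r$, and we assume:
\begin{itemize}
\item[(H)] $L$ satisfies \eqref{coeff}, $f\in C^1(\R)$ is nonnegative and nondecreasing, and $u\geq0$ is a stable solution of $-Lu=f(u)$ in $\Omega$. If $\Omega=B_1^+$, then $u=0$ on $\partial^0B_1^+$.
\end{itemize}
By the \emph{data} we mean $n$, $c_0$, $C_0$, and an upper bound for $\|DA\|_{L^\infty}+\|b\|_{L^\infty}$.

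\begin{theorem}\label{thm:bdy}
There is an absolute constant $n_0\geq26$ with the following property. Assume {\rm(H)} in $B_1^+$, and let
\begin{equation}\label{range}
2\leq q<\begin{cases}
4&\text{if }n\leq18,\\
q_n(\sqrt{2n-5}-2)&\text{if }19\leq n\leq24,\\
q_n(\sqrt{n-3})&\text{if }25\leq n<n_0,\\
q_n^\star&\text{if }n\geq n_0.
\end{cases}
\end{equation}

Then
\[
\|\nabla u\|_{L^q(B_{1/2}^+)}\leq C\|u\|_{L^1(B_1^+)},
\]
where $C$ depends only on $q$ and the data.
\end{theorem}

\begin{theorem}\label{thm:int}
Assume {\rm(H)} in $B_1$, and let
\[
2\leq q<\begin{cases}
6&\text{if }n\leq6,\\
q_n(\sqrt{2n-3}-2)&\text{if }7\leq n\leq25,\\
q_n^\star&\text{if }n\geq26.
\end{cases}
\]

Then $\|\nabla u\|_{L^q(B_{1/2})}\leq C\|u\|_{L^1(B_1)}$, where $C$ depends only on $q$ and the data.
\end{theorem}

For $n=26$, the exponents of~\cite{E2} and~\cite{HZZ} are about $2.05$ and $2.29$. Ours are about $3.61$ at the boundary and $q_{26}^\star=26/7\approx3.71$ in the interior. Under (H), Theorem~\ref{thm:int} improves on the exponent of~\cite{HZZ} for $n=4,5$ and for all $n\geq10$.

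\begin{remark}[Optimality]
For $n\geq11$, both estimates fail at $q=q_n^\star$. Let $\kappa=\frac n2-2-\sqrt{n-1}$. By~\cite{BV}, $u^\star=|x|^{-\kappa}-1$ is the increasing limit of classical stable solutions $u_\lambda$ of $-\Delta u=\lambda(1+u)^{1+2/\kappa}$ in $B_1$ with zero boundary values. Since $|\nabla u^\star|=\kappa|x|^{-n/q_n^\star}$, the gradients $\nabla u_\lambda$ are unbounded in $L^{q_n^\star}$ near the origin. For an example in $B_1^+$, compose $u_\lambda$ with
\[
x\mapsto\big(x'/4,\ \psi(x_n)-(1-|x'|^2/16)^{1/2}\big),
\]
where $\psi$ is smooth, $\psi'>0$, $\psi(0)=0$, $\psi(1/4)=1$, and $\psi(1)=3/2$.
\end{remark}

\begin{remark}
It is natural to expect the range $q<q_n^\star$ for every $n\geq7$. We do not prove this for $n\leq25$, nor at the boundary for $n<n_0$. The constant $n_0$ is effective, but the value given by our proof is very large and we have not computed it.
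\end{remark}

Let $|p|_A^2=a_{ij}p_ip_j$. Stability enters only through the inequality of~\cite{E1},
\begin{equation}\label{stab}
\int_\Omega f'(u)\xi^2\leq\int_\Omega\big|\nabla\xi-\tfrac12\xi A^{-1}\bb\big|_A^2\qquad\text{for all }\xi\in W^{1,2}_0(\Omega),
\end{equation}
which one gets by testing the inequality for $\varphi$ with $\xi^2/\varphi$. We use it to estimate
\[
\A:=\big(|D^2u|^2-|\nabla|\nabla u||^2\big)^{1/2}\qquad\text{and}\qquad P:=\tfrac12|\nabla u|_A^2+F(u),\quad F(u):=\int_0^uf.
\]
The first quantity is that of Sternberg and Zumbrun~\cite{SZ}. The second is the classical $P$-function; see~\cite{M}. For the Laplacian one has $|\nabla P|\leq C|\nabla u|\A$, a fact also used in~\cite{HZZ}. Hence $\A$ controls $\nabla\sqrt P$, while $\sqrt P$ controls $|\nabla u|$.

The main new ingredient is a bound for $\A$ against weights with arbitrarily many poles. Let $d\in\{n-1,n\}$ and let $x^{(d)}$ be the projection of $x$ onto $\R^d\subset\R^n$. Given $\sigma,N,\rho>0$, finitely many \emph{poles} $y\in\R^d$, and masses $m_y\geq0$ with $\sum m_y=1$, we define
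\begin{equation}\label{weight}
\eta(x):=\Big(\sum_ym_yR_y(x)^{-N}\Big)^{\sigma/N},\qquad R_y(x):=\big(|x^{(d)}-y|^2+\rho^2\big)^{1/2}.
\end{equation}

\begin{theorem}\label{thm:weight}
Assume {\rm(H)} and $\|A-I\|_{L^\infty}+\|DA\|_{L^\infty}+\|b\|_{L^\infty}\leq\varepsilon\leq\frac12$. Suppose that one of the following holds:
\begin{itemize}
\item[(I)] $\Omega=B_1$, $d=n$, $N<n-3$, and $\sigma<\min\{\sqrt{n-1},\sqrt{2n-3}-2\}$;
\item[(II)] $\Omega=B_1^+$, $d=n-1$, $N<n-4$, and $\sigma<\min\{\sqrt{n-3},\sqrt{2n-5}-2\}$;
\item[(III)] $\Omega=B_1^+$, $d=n\geq n_0$, the poles lie in $\{x_n=0\}$, $N\leq n-3-\frac12\sqrt n$, and $\frac n2\leq\sigma^2<n-1$.
\end{itemize}

Then
\[
\int_{\Omega_{1/2}}\A^2\eta^2\leq(C+C_\rho\,\varepsilon)\int_\Omega P,
\]
where $C=C(n,\sigma,N)$ and $C_\rho=C(n,\sigma,N,\rho)$.
\end{theorem}

For one pole in the interior, the proof amounts to combining the Sternberg--Zumbrun inequality with a Hardy inequality on the level sets of $u$, an idea of Cabr\'e~\cite{C19}. Adding up one-pole estimates gives only $N=2\sigma$. The point is that $N$ can be taken close to $n$, and the exponent $q_n(\sigma)$ corresponds to $N=n\sigma/(1+\sigma)$. The error $C_\rho\varepsilon$ is dealt with by an iteration over scales.

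Unlike~\cite{E2}, we need neither third derivatives of $u$ nor continuity of $b$. The approximation procedure of~\cite{E3}, which requires $f$ to be convex, can therefore be avoided.

\begin{theorem}\label{thm:global}
Let $\Omega$ be a bounded $C^{1,1}$ domain, let $L$ satisfy \eqref{coeff}, and let $f\in C^1(\R)$ be nonnegative and nondecreasing. Let $u\geq0$ be a stable solution of \eqref{pb}, and let $q$ satisfy \eqref{range}.

Then $\|\nabla u\|_{L^q(\Omega)}\leq C\|u\|_{L^1(\Omega)}$, where $C$ depends only on $\Omega$, $q$, and the data.
\end{theorem}

\begin{remark}
The bound passes to extremal solutions, which are $L^1$ limits of stable ones. For $n\geq n_0$, Sobolev's inequality gives a global $L^p$ bound for $u$ in the optimal range $p<2n/(n-4-2\sqrt{n-1})$. The interior $L^p$ bound for the Laplacian, for all $n\geq11$, is announced in~\cite{HZZ}, as is a work on boundary regularity with variable coefficients.
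\end{remark}

\subsection{Outline of the article}
Section~\ref{sec:hess} contains the unweighted Hessian estimates. Theorem~\ref{thm:weight} is proved in Section~\ref{sec:weight}, and the other theorems in Section~\ref{sec:main}. Appendix~\ref{app} contains an embedding lemma for the weights \eqref{weight}.

\section{Boundary Hessian estimates}\label{sec:hess}

Assume (H) and $\|DA\|_{L^\infty}+\|b\|_{L^\infty}\leq\varepsilon$, with $\varepsilon$ not necessarily small. By the linear theory~\cite[Chapter 9]{GT}, $u\in W^{2,p}(\Omega_r)$ for all $p<\infty$ and $r<1$. We write
\[
w=|\nabla u|,\qquad\nu=\nabla u/w,\qquad t=\nu\cdot e_n,\qquad\text{so that}\quad\A=w|D\nu|.
\]
On $\partial^0B_1^+$ we have $\nabla u=we_n$. We also set
\[
v:=\nabla u\ \text{ if }\Omega=B_1,\qquad v:=(u_1,\dots,u_{n-1},\min\{u_n,0\})\ \text{ if }\Omega=B_1^+,\qquad\hat v:=v/|v|.
\]
The functions of $\nabla u$ that we integrate by parts are locally Lipschitz and piecewise smooth. They are differentiated a.e., using that the gradient of a Sobolev function vanishes a.e.\ on each level set. In particular, $w|D\nu|$ and $|v||D\hat v|$ are taken to be zero where $w=0$ and $v=0$, respectively.

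We will need the functions
\[
\alpha(t):=(1-t)\Big(1-\frac{t_+}4\Big)+\frac{t_+^3}{32},\qquad\beta(t):=(1-t)\Big(1-t+\frac{t_+}4\Big).
\]
For $|t|\leq1$ they satisfy
\begin{equation}\label{ab}
\alpha\geq\tfrac1{32},\qquad\beta w^2\leq4|v|^2,\qquad\alpha-\beta\geq2t\ \text{ if }t\leq0,\qquad\alpha-\beta\geq\tfrac t{32}\ \text{ if }t\geq0.
\end{equation}

The next lemma uses the test function $|\nabla u|-u_n$ of~\cite{CFRS}. The negative part of $u_n$ was used as a test function in half-spaces in~\cite{DF}.

\begin{lemma}\label{lem:sz}
For all $\xi\in C^{0,1}_c(B_1)$ we have
\begin{align}
\int_\Omega|v|^2|D\hat v|_A^2\,\xi^2&\leq\int_\Omega|v|^2|\nabla\xi|_A^2+C\RR,\label{sz1}\\
\int_\Omega\alpha(t)w^2|D\nu|_A^2\,\xi^2&\leq\int_\Omega\beta(t)w^2|\nabla\xi|_A^2+C\RR,\label{sz2}
\end{align}
where $|D\nu|_A^2=\sum_k|\nabla\nu_k|_A^2$, $C=C(n,c_0,C_0)$, and
\[
\RR:=\varepsilon\int_\Omega\big(w|D^2u|\xi^2+w^2|\xi||\nabla\xi|+\varepsilon w^2\xi^2\big).
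\]
\end{lemma}

\begin{proof}
Differentiating the divergence form of the equation weakly, we get
\begin{equation}\label{lin}
\Big|\int_\Omega A\nabla u_k\cdot\nabla\psi_k-f'(u)u_k\psi_k\Big|\leq C\varepsilon\int_\Omega w|D\psi|
\end{equation}
for all $\psi\in W^{1,2}_0(\Omega;\R^n)$ vanishing near $\partial B_1$. For each $\psi$ below, the right-hand side is at most $C\RR$. Likewise, for $\cc=|v|$ and $\cc=w-u_n$, which vanish on $\partial^0B_1^+$ in the boundary case, \eqref{stab} gives
\begin{equation}\label{stabc}
\int_\Omega f'(u)\cc^2\xi^2\leq\int_\Omega\Big(A\nabla\cc\cdot\nabla(\cc\,\xi^2)+\cc^2|\nabla\xi|_A^2\Big)+C\RR.
\end{equation}

Take $\cc=|v|$ and $\psi=v\xi^2$. Then $u_k\psi_k=\cc^2\xi^2$ and
\[
A\nabla u_k\cdot\nabla\psi_k=A\nabla\cc\cdot\nabla(\cc\,\xi^2)+|v|^2|D\hat v|_A^2\xi^2.
\]
Comparing \eqref{lin} with \eqref{stabc} proves \eqref{sz1}. In the same way, $\cc=w-u_n$ and $\psi=\cc\,\xi^2(\nu-e_n)$ give
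\begin{equation}\label{sz3}
\int_\Omega(1-t)w^2|D\nu|_A^2\xi^2\leq\int_\Omega(1-t)^2w^2|\nabla\xi|_A^2+C\RR.
\end{equation}

Finally, take $\psi=wt_+^2\xi^2(e_n-t\nu)$. Now $u_k\psi_k=0$, and \eqref{lin} yields
\[
\int_\Omega t_+^3w^2|D\nu|_A^2\xi^2\leq\int_\Omega w^2A\nabla t\cdot\nabla(t_+^2\xi^2)+C\RR.
\]
Since $|\nabla t|_A^2\leq2(1-t)|D\nu|_A^2$, Young's inequality leads to
\[
\int_\Omega\big(\tfrac12t_+^3-4t_+(1-t)\big)w^2|D\nu|_A^2\xi^2\leq4\int_\Omega t_+(1-t)w^2|\nabla\xi|_A^2+C\RR.
\]
Dividing by $16$ and adding \eqref{sz3}, we obtain \eqref{sz2}.
\end{proof}

The following is a version for strong solutions of the Hessian and energy bounds in~\cite{CFRS,E2}.

\begin{proposition}\label{prop:hess}
We have $|\nabla\sqrt P|\leq C(\A+\varepsilon w)$ a.e. Moreover, for $\frac12\leq r<R<1$,
\begin{equation}\label{hess}
\int_{\Omega_r}\big(\A^2+w|D^2u|+|\nabla\sqrt P|^2\big)\leq\frac{C}{(R-r)^2}\int_{\Omega_R}P
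\end{equation}
and
\begin{equation}\label{PL1}
\int_{\Omega_r}P\leq C_r\|u\|_{L^1(\Omega)}^2,
\end{equation}
where $C$ depends only on the data, and $C_r$ also on $r$.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{We prove the pointwise bound and \eqref{hess}.}

The matrix $D^2u=\nabla w\otimes\nu+wD\nu$ is symmetric, so $D^2u=(\partial_\nu w)\,\nu\otimes\nu+O(\A)$. The equation then gives $|\nu|_A^2\,\partial_\nu w=-f(u)+O(\A+\varepsilon w)$. Hence
\[
|D^2u|\leq C(f(u)+\A+\varepsilon w),\qquad|\nabla P|\leq Cw(\A+\varepsilon w).
\]
As $P\geq c_0w^2/2$, the pointwise bound follows.

The field $|\nabla u|_A^2\,\nu-2Pe_n$ has divergence $-2f(u)w+O(w\A+\varepsilon w^2)$, and in the boundary case it vanishes on $\partial^0B_1^+$. If $\zeta$ is a cut-off between $B_r$ and $B_R$, we deduce
\[
\int_\Omega w|D^2u|\zeta^2\leq C\int_\Omega(w\A+w^2)\zeta^2+C\int_\Omega P|\nabla(\zeta^2)|.
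\]
Inserting this in \eqref{sz2} with $\xi=\zeta$ and using Young's inequality, we obtain \eqref{hess}.

\medskip\noindent
\textbf{Step 2.} \emph{We prove \eqref{PL1}.}

Let $U=w+u$. By monotonicity $F(u)\leq uf(u)$, so testing the equation with $u\zeta^2$ gives
\begin{equation}\label{PU}
\int_{\Omega_r}P\leq C(R-r)^{-2}\int_{\Omega_R}U^2.
\end{equation}
Let $p=2n/(n-1)$. By \eqref{hess}, \eqref{PU}, Sobolev's inequality for $\sqrt P$ and $u$, and interpolation,
\[
\|U\|_{L^p(\Omega_r)}\leq\frac{C}{(R-r)^2}\|U\|_{L^2(\Omega_R)}\leq\frac12\|U\|_{L^p(\Omega_R)}+\frac{C}{(R-r)^{C}}\|U\|_{L^{1/3}(\Omega_R)}.
\]
The usual iteration on the radii removes the first term on the right. It remains to bound $w$ in $L^{1/3}(\Omega_R)$. Testing $-Lu\geq0$ with $x_n^2\zeta^2/(u+\kappa)$, for $\kappa>0$ and a cut-off $\zeta$ equal to $1$ on $B_R$, gives $\|x_nw/(u+\kappa)\|_{L^2(\Omega_R)}\leq C_R$. By H\"older's inequality,
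\[
\|w\|_{L^{1/3}(\Omega_R)}\leq C_R\|u+\kappa\|_{L^1(\Omega)}\|1/x_n\|_{L^{2/3}(\Omega)}.
\]
We let $\kappa\to0$ and use \eqref{PU} once more.
\end{proof}

\section{Weighted Hessian estimates}\label{sec:weight}

Let $\eta$ be as in \eqref{weight}. At each point $x$, we denote by $\av{\cdot}$ and $\Cov$ the mean and the covariance over the poles, with probabilities proportional to $m_yR_y(x)^{-N}$. Set
\[
z^y:=\nabla\log R_y,\quad z:=\av{z^y},\quad S:=\Cov(z^y,z^y),\quad\ell^2:=\av{R_y^{-2}},\quad\Sigma:=\ell^2-|z|^2.
\]
The matrix $S$ is nonnegative. Since $|z^y|\leq R_y^{-1}$, both $\tr S$ and the variance of $R_y^{-1}$ are at most $\Sigma$. Jensen's inequality gives $\eta\leq\ell^\sigma$. By direct differentiation,
\begin{equation}\label{diff}
\nabla\eta=-\sigma\eta z,\qquad\nabla\av{g_y}=\av{\nabla g_y}-N\Cov(g_y,z^y)
\end{equation}
for any smooth functions $g_y$. If $I_d$ is the projection onto $\R^d$, then $Dz^y=R_y^{-2}I_d-2z^y\otimes z^y$, and hence
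\begin{equation}\label{Gamma}
\Gamma:=Dz-2\sigma z\otimes z=\ell^2I_d-(2+2\sigma)\,z\otimes z-(N+2)S.
\end{equation}
We write $\Div V:=\eta^{-2}\div(\eta^2V)=\div V-2\sigma z\cdot V$.

\begin{lemma}\label{lem:point}
Let $X$ be $\nabla u$ or $v$, assuming $d=n-1$ if $X\neq\nabla u$. Let $e=X/|X|$, let $\Pi$ be the projection onto $T=e^\perp$, and write $z=z_ee+z_T$ with $z_T\in T$. Let $J:=De-z_e\Pi+e\otimes z_T$, where $(De)_{ik}=\partial_ie_k$.

Then, a.e.\ in $\{X\neq0\}$,
\begin{equation}\label{point}
\begin{split}
&|De|^2-\sigma^2|z|^2+2|X|^{-2}\Div(|X|^2z_T)\\
&\qquad\geq|J|^2+(2d-n-1-\sigma^2)|z|^2+(n-6-4\sigma)|z_T|^2+2(d-3-N)\Sigma.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
If a smooth field $Z$ satisfies $Z_lX_k(\partial_lX_k-\partial_kX_l)=0$, then expanding the divergence of $|X|^2Z_T=|X|^2Z-(Z\cdot X)X$ gives
\begin{equation}\label{divid}
\div(|X|^2Z_T)=|X|^2\big(\tr_TDZ+Z\cdot\partial_ee-Z_e\div e\big).
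\end{equation}
The condition holds for every $Z$ if $X=\nabla u$, and whenever $Z_n=0$ if $X=v$. Taking $Z=z$ and completing the square, we find
\begin{equation}\label{square}
|De|^2+2|X|^{-2}\Div(|X|^2z_T)=|J|^2-(\dim T)z_e^2-|z_T|^2+2\tr_T\Gamma.
\end{equation}
By \eqref{Gamma}, $\tr_T\Gamma\geq(d-1)(|z|^2+\Sigma)-(2+2\sigma)|z_T|^2-(N+2)\Sigma$, and \eqref{point} follows.
\end{proof}

This lemma suffices for cases (I) and (II). In case (III) it can be paired with \eqref{sz1} only where $u_n\leq0$. Where $u_n>0$ we use a field of Pohozaev type, whose divergence has a favorable sign because $f\geq0$, together with a small multiple of \eqref{sz2}. The latter causes a loss where $u_n\leq0$. We compensate for it with a further field, which has no flux through $\partial^0B_1^+$ because of the Dirichlet condition.

\begin{lemma}\label{lem:bdy}
There is an absolute constant $n_0$ such that the following holds in case {\rm(III)}. There are $\delta,c,C>0$ depending only on $n$, and a field $V=V(x,\nabla u)$, locally Lipschitz in its arguments, such that $|V|\leq C\ell w^2$, $V\cdot e_n=0$ on $\partial^0B_1^+$, and
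\begin{equation}\label{calib}
\QQ-\sigma^2|z|^2W+\Div V\geq c\,\ell^2w^2-\ell w(\Delta u)_+\quad\text{a.e.\ in }B_1^+,
\end{equation}
where $\QQ:=|v|^2|D\hat v|^2+\delta\alpha(t)\A^2$ and $W:=|v|^2+\delta\beta(t)w^2$.
\end{lemma}

\begin{proof}
In this proof $C$ denotes absolute constants, independent of $n$ and of three parameters $M\geq1$, $t_0\in(0,\frac12)$, and $\Lambda\geq1$. We fix these parameters in this order, independently of $n$, and then take $n$ large. Let $\delta=M/n$.

\medskip\noindent
\textbf{Step 1.} \emph{Definition of $V$ and first estimates.}

Let $z_\nu$, $z_T$, $J$ be as in Lemma~\ref{lem:point} for $X=\nabla u$. Put $e_T=e_n-t\nu$ and $s=|e_T|=\sqrt{1-t^2}$. A prime denotes the projection onto $\R^{n-1}$. Since the poles lie in $\{x_n=0\}$, we have $z^y_n=x_nR_y^{-2}$, and so $z_n\geq0$. Define
\[
V_1:=\begin{cases}
2w^2z_T&\text{if }u_n\leq0,\\
2\big(|\nabla'u|^2z'-(z\cdot\nabla'u)\nabla'u\big)+2(1-t)z_n\big(w^2e_n-2u_n\nabla u\big)&\text{if }u_n>0.
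\end{cases}
\]
The two expressions agree when $u_n=0$. Next, let
\[
\chi(t):=(1-t_+/t_0)_+,\qquad g:=\av{g_y},\qquad g_y:=R_y^{-1}\big(4+\exp(-\Lambda x_n/R_y)\big),
\]
so that $4|z|\leq g\leq5\ell$, and set
\[
V:=V_1+\delta w^2\big(2\alpha(t)z_T-\chi(t)g\,e_T\big).
\]
On $\partial^0B_1^+$ either $w=0$ or $t=1$, so $V\cdot e_n=0$ there. The left-hand side of \eqref{calib} equals $w^2(E_1+\delta E_2+\delta E_3)$, where
\begin{align*}
w^2E_1&=|v|^2|D\hat v|^2-\sigma^2|z|^2|v|^2+\Div V_1,\\
w^2E_2&=\alpha\A^2-\sigma^2|z|^2\beta w^2+2\Div(\alpha w^2z_T),\\
w^2E_3&=-\Div(\chi g\,w^2e_T).
\end{align*}

Let $E_0$ be the left-hand side of \eqref{point} for $X=\nabla u$. For large $n$,
\[
E_0\geq\DD:=|J|^2+\tfrac n2|z_T|^2+\sqrt n\,\Sigma.
\]
The definition of $J$ gives
\begin{equation}\label{Jb}
|\div\nu-(n-1)z_\nu|\leq\sqrt n\,|J|,\qquad|\partial_\nu\nu|\leq|J|+|z|,\qquad|\nabla t|\leq s(|J|+|z|).
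\end{equation}
Since $E_2=\alpha E_0+(\alpha-\beta)\sigma^2|z|^2+2\alpha'z_T\cdot\nabla t$ and $\alpha\geq\frac1{32}$, we get
\begin{equation}\label{E2}
E_2\geq\tfrac1{64}\DD+(\alpha-\beta)\sigma^2|z|^2-C|z|^2.
\end{equation}

By \eqref{divid} with $Z=e_n$,
\[
E_3=\chi g\,\big(t\div\nu-e_n\cdot\partial_\nu\nu+2\sigma z_T\cdot e_T\big)-\chi\,e_T\cdot\nabla g-\chi'g\,e_T\cdot\nabla t.
\]
For fixed $x_n$, $g_y$ is a $5$-Lipschitz function of $R_y^{-1}$. Hence $|\Cov(g_y,z^y)|\leq5\Sigma$, and \eqref{diff} gives
\[
-e_T\cdot\nabla g\geq\Lambda s^2G-5\ell^2-5n\Sigma,\qquad G:=\av{R_y^{-2}\exp(-\Lambda x_n/R_y)}\in[0,\ell^2].
\]
With \eqref{Jb}, and taking $\chi'=0$ outside $(0,t_0)$, we obtain
\begin{equation}\label{E3}
\begin{split}
E_3\geq{}&\chi\big[(n-1)g\,tz_\nu+\Lambda s^2G\big]-C|\chi'|\,\ell(|J|+\ell)\\
&-C\chi\big[(1+\sqrt n|t|)\ell|J|+\sqrt n\,\ell|z_T|+\ell^2+n\Sigma\big].
\end{split}
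\end{equation}

\medskip\noindent
\textbf{Step 2.} \emph{We prove that, where $t>0$,}
\begin{equation}\label{E1}
\widetilde E_1:=E_1+\ell\,\frac{(\Delta u)_+}{w}\geq(1-Ct)|z|^2+\frac{s^2}2\sqrt n\,\Sigma-\frac8n\big(|J|^2+|z|^2\big).
\end{equation}

We may assume $t<1$, because $E_1=0$ a.e.\ in $\{t=1\}$. Write $\nu=se+te_n$ with $e=\hat v$. Decompose $z=z_ee+z''+z_ne_n$, with $z''$ in $T'':=\{e,e_n\}^\perp$. The computation \eqref{square}, carried out for the $\R^{n-1}$-valued fields $\nabla'u$ and $z'$, gives
\[
|v|^2|D\hat v|^2+2\Div(|\nabla'u|^2z'')\geq w^2s^2\big(2\tr_{T''}\Gamma-(n-2)z_e^2-|z''|^2\big).
\]
On the other hand, $\div(w^2e_n-2u_n\nabla u)=-2u_n\Delta u$. Therefore
\[
\Div\big(z_n(w^2e_n-2u_n\nabla u)\big)=w^2\,\mathfrak m(\Gamma)-2z_nu_n\Delta u,
\]
where, for a symmetric matrix $Y$,
\[
\mathfrak m(Y):=(1-2t^2)Y_{nn}-2st\,Y_{en}=s^2(Y_{ee}+Y_{nn})-Y_{\nu\nu}.
\]
Using $z_n\geq0$, $4t(1-t)\leq1$, $|e_n-2t\nu|=1$, and \eqref{Jb}, we arrive at
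\[
\widetilde E_1\geq2\big[s^2\tr_{T''}\Gamma+(1-t)\mathfrak m(\Gamma)\big]-s^2\big[(n-2)z_e^2+|z''|^2+\sigma^2|z|^2\big]-2sz_n(|J|+|z|).
\]
The first bracket is linear in $\Gamma$, and we evaluate it on the three matrices in \eqref{Gamma}, recalling that $1-t=s^2/(1+t)$. On $I$ it is at least $s^2(n-1-2t)$. On $z\otimes z$ it is at most $s^2(|z''|^2+z_n^2+2t|z|z_n)$. On $S$ it is at most $s^2\tr S\leq s^2\Sigma$, by the second formula for $\mathfrak m$. As $\sigma^2\leq n-1$, it follows that
\[
\begin{split}
\widetilde E_1\geq{}&s^2\big[(1-4t)|z|^2+(n-7-4\sigma)(|z''|^2+z_n^2)-8(1+\sigma)t|z|z_n+2(n-5-N)\Sigma\big]\\
&-2sz_n(|J|+|z|).
\end{split}
\]
For large $n$ we have $n-7-4\sigma\geq n/2$ and $2(n-5-N)\geq\sqrt n/2$. By Young's inequality,
\[
8(1+\sigma)t|z|z_n\leq\tfrac n4z_n^2+Ct^2|z|^2,\qquad2sz_n(|J|+|z|)\leq\tfrac n4s^2z_n^2+\tfrac8n(|J|^2+|z|^2),
\]
and \eqref{E1} follows.

\medskip\noindent
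\textbf{Step 3.} \emph{We prove \eqref{calib} where $t>0$.}

By \eqref{ab} and $\sigma^2\geq n/2$, we have $\delta(\alpha-\beta)\sigma^2\geq Mt/64$. Fix $M\geq1024$ such that $M/64$ exceeds the constant $C$ in \eqref{E1}. For large $n$, \eqref{E2} and \eqref{E1} give
\[
\widetilde E_1+\delta E_2\geq\frac12|z|^2+\frac\delta{128}|J|^2+\Big(\frac{s^2}2+\frac\delta{64}\Big)\sqrt n\,\Sigma.
\]
This settles the region $t\geq t_0$, where $E_3=0$. If $0<t<t_0$, then $s^2\geq\frac34$, and \eqref{E3} with Young's inequality gives
\[
\delta E_3\geq-\frac\delta{128}|J|^2-CM\Big(t_0+\frac1{\sqrt n}+\frac1{nt_0^2}\Big)\ell^2-CM\Sigma.
\]
Fix $t_0$ with $CMt_0\leq\frac18$. Since $\ell^2=|z|^2+\Sigma$, the sum of the last two lower bounds is at least $\ell^2/4$ for large $n$.

\medskip\noindent
\textbf{Step 4.} \emph{We prove \eqref{calib} where $t\leq0$.}

Here $E_1=E_0\geq\DD$ and $\chi=1$. From $0\leq z_n=tz_\nu+z_T\cdot e_n$ we get
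\[
z_n\leq|t|\ell+|z_T|,\qquad tz_\nu\geq|tz_\nu|-2|z_T|\geq|t||z|-3|z_T|.
\]
Consequently,
\[
g\,tz_\nu\geq4|t|\ell^2-4\Sigma-15\ell|z_T|.
\]
Moreover, $G\geq\ell^2-\Lambda\av{R_y^{-1}z_n^y}\geq\ell^2-\Lambda(\ell z_n+\Sigma)$, and so
\[
s^2G\geq\ell^2-(1+\Lambda)|t|\ell^2-\Lambda(\ell|z_T|+\Sigma).
\]
We insert these bounds in \eqref{E3} and use $C\sqrt n|t|\ell|J|\leq n|t|\ell^2+C|J|^2$. In \eqref{E2} we use $(\alpha-\beta)\sigma^2|z|^2\geq-2n|t|\ell^2$. The total coefficient of $|t|\ell^2$ is then $n-4-\Lambda-\Lambda^2$. Once $n$ is so large that this is nonnegative, we have
\[
E_2+E_3\geq(\Lambda-C)\ell^2-C|J|^2-Cn(\ell|z_T|+\Sigma).
\]
Since $CM\ell|z_T|\leq\frac n2|z_T|^2+CM\delta\ell^2$, it follows that
\[
E_1+\delta(E_2+E_3)\geq(1-C\delta)|J|^2+(\sqrt n-CM)\Sigma+\delta(\Lambda-CM)\ell^2.
\]
We fix $\Lambda=CM+1$. For large $n$ the right-hand side is at least $\delta\ell^2$.
\end{proof}

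\begin{proof}[Proof of Theorem~\ref{thm:weight}]
In cases (I) and (II), let $\QQ=|v|^2|D\hat v|^2$, $W=W_*=|v|^2$, and $V=2(|v|^2z-(z\cdot v)v)$. The hypotheses say that $2d-n-1-\sigma^2$, $2d-7-4\sigma-\sigma^2$, and $d-3-N$ are positive. Hence the right-hand side of \eqref{point} is at least $c\ell^2$. In case (III), take $\QQ$, $W$, $V$ from Lemma~\ref{lem:bdy}, and $W_*=w^2$. In all cases $V$ has no flux through the flat boundary, $W\leq CW_*$, $|V|\leq C\ell W_*$, and
\begin{equation}\label{all}
\QQ-\sigma^2|z|^2W+\Div V\geq c\,\ell^2W_*-\ell w(\Delta u)_+.
\end{equation}
Since $f\geq0$, we also have $(\Delta u)_+\leq C\varepsilon(|D^2u|+w)$.

Let $\zeta$ be a cut-off between $B_{1/2}$ and $B_{3/4}$, and let $\xi=\eta\zeta^{1+\sigma}$. Both $\|\xi\|_{C^{0,1}}$ and $\ell$ are bounded by $C_\rho$. By \eqref{hess}, Lemma~\ref{lem:sz} holds with Euclidean norms, up to errors bounded by $\mathcal E:=C_\rho\varepsilon\int_\Omega P$. Thus
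\[
\int_\Omega\QQ\xi^2\leq\int_\Omega W|\nabla\xi|^2+\mathcal E\leq\int_\Omega\sigma^2|z|^2W\xi^2+C\int_\Omega W_*\eta^2\zeta^{2\sigma}(1+\ell\zeta)+\mathcal E.
\]
We multiply \eqref{all} by $\xi^2$ and integrate the divergence by parts. This gives
\[
\int_\Omega W_*\eta^2\zeta^{2\sigma}(\ell\zeta)^2\leq C\int_\Omega W_*\eta^2\zeta^{2\sigma}(1+\ell\zeta)+C\mathcal E.
\]
Where $\ell\zeta$ exceeds a large constant, the integral on the right is absorbed by the left-hand side. Elsewhere $\eta^2\zeta^{2\sigma}\leq(\ell\zeta)^{2\sigma}\leq C$. Therefore
\[
\int_\Omega|v|^2|\nabla\xi|^2\leq C\int_\Omega W_*\eta^2\zeta^{2\sigma}(1+\ell\zeta)^2\leq C\int_\Omega P+C\mathcal E.
\]
The theorem now follows from \eqref{sz2} and \eqref{ab}.
\end{proof}

\section{Boundary $W^{1,q}$ estimate}\label{sec:main}

\begin{proof}[Proof of Theorems~\ref{thm:bdy} and~\ref{thm:int}]
We prove the estimates in $\Omega_R$ for every $R<1$. Adding superfluous variables preserves \eqref{stab}, so we may assume $n\geq6$. The upper bound for $q$ in the statements is then $q_n(\sigma_*)$, where
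\[
\sigma_*=\begin{cases}
\min\{\sqrt{n-1},\sqrt{2n-3}-2\}&\text{if }\Omega=B_1,\\
\min\{\sqrt{n-3},\sqrt{2n-5}-2,\frac n4-1\}&\text{if }\Omega=B_1^+,\ n<n_0,\\
\sqrt{n-1}&\text{if }\Omega=B_1^+,\ n\geq n_0.
\end{cases}
\]
Take $\sigma$ slightly below $\sigma_*$. In the three cases, $n/(1+\sigma)$ exceeds $3$, $4$, and $3+\frac12\sqrt n$, respectively. (In the first case we use $3\sqrt{2n-3}\leq n+3$, which is $(n-6)^2\geq0$.) Hence, for $N$ slightly above $n\sigma/(1+\sigma)$, the pair $(\sigma,N)$ satisfies (I), (II), or (III), respectively. It satisfies the conditions on $\sigma$ and $N$ in (I) in all three cases. The exponent
\[
p:=\frac{2N}{N-2\sigma}
\]
is as close to $q_n(\sigma_*)$ as we wish, so we may assume $q<p$. Define
\[
\PP_r(x):=r^{-n}\int_{\Omega\cap B_r(x)}P.
\]

\medskip\noindent
\textbf{Step 1.} \emph{There is $C_1=C_1(n,\sigma,N)$ such that, for every $\theta\in(0,\frac14)$,}
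\[
\|\PP_\theta\|_{L^{p/2}(\Omega_{1/4})}\leq C_1\int_\Omega P
\]
\emph{whenever $\|A-I\|_{L^\infty}+\|DA\|_{L^\infty}+\|b\|_{L^\infty}\leq\varepsilon_\theta$, for some $\varepsilon_\theta>0$.}

Consider any sequence of solutions satisfying (H), with operators for which this sum of norms tends to zero. Multiplying them by constants, we may assume $\int_\Omega P_k=1$. By \eqref{hess}, a subsequence of $\sqrt{P_k}$ converges to some $h$, weakly in $W^{1,2}(\Omega_r)$ and strongly in $L^2(\Omega_r)$, for all $r<1$.

We apply Theorem~\ref{thm:weight} in a fixed ball or half-ball, with a fixed weight, and let $k\to\infty$. The term $C_\rho\varepsilon$ disappears. By the pointwise bound in Proposition~\ref{prop:hess} and lower semicontinuity, $h$ satisfies the hypothesis of Lemma~\ref{lem:embed}. Thus $\|h\|_{L^p(\Omega_{1/2})}\leq C(n,\sigma,N)$.

For fixed $\theta$, the functions $\PP_{k,\theta}$ converge uniformly in $\Omega_{1/4}$ to $\theta^{-n}\int_{\Omega\cap B_\theta(\cdot)}h^2$. The $L^{p/2}(\Omega_{1/4})$ norm of this limit is at most $|B_1|\,\|h\|_{L^p(\Omega_{1/2})}^2$. The claim follows by contradiction.

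\medskip\noindent
\textbf{Step 2.} \emph{We prove that, for every $\gamma>0$, $R<1$, and all small $r$,}
\begin{equation}\label{growth}
\|\PP_r\|_{L^{p/2}(\Omega_R)}\leq Cr^{-\gamma}\|u\|_{L^1(\Omega)}^2,
\end{equation}
\emph{with $C$ and the smallness of $r$ depending only on $\gamma$, $R$, $\sigma$, $N$, and the data.}

Let $R'=(1+R)/2$ and $x\in\Omega_{R'}$. Let $x_0=x$ if $\Omega=B_1$ or if $x_n/r$ exceeds a large constant, and let $x_0=(x',0)$ otherwise. We make an affine change of variables centered at $x_0$, at a scale comparable to $r$, which turns $A(x_0)$ into $I$ and preserves horizontal hyperplanes and their orientation. It preserves \eqref{stab}, multiplies $P$ by a constant, and distorts balls by a bounded factor. The new coefficients satisfy $\|A-I\|_{L^\infty}+\|DA\|_{L^\infty}+\|b\|_{L^\infty}\leq Cr$. Hence Step 1 gives
\[
r^{-n}\int_{\Omega\cap B_r(x)}\PP_{\theta r}^{p/2}\leq C_2\,\PP_{\kappa r}(x)^{p/2}\qquad\text{for small }\theta\text{ and }r\leq r_\theta,
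\]
where $C_2$ and $\kappa\geq2$ do not depend on $\theta$.

Let $\Phi(r,s)=\int_{\Omega_s}\PP_r^{p/2}$. Integrating in $x$, we find
\[
\Phi(\theta r,s)\leq C_3\,\Phi(\kappa r,s+r)\qquad\text{if }r\leq r_\theta\text{ and }s+r\leq R',
\]
with $C_3$ independent of $\theta$. Fix $\theta$ such that $\vartheta:=\theta/\kappa$ satisfies $C_3\leq\vartheta^{-\gamma p/2}$, and then a small $r_*$. By iteration,
\[
\Phi(\vartheta^jr_*,R)\leq\vartheta^{-j\gamma p/2}\,\Phi(r_*,R+r_*)\qquad\text{for all }j\geq0.
\]
The last factor is at most $C\|u\|_{L^1(\Omega)}^p$, by \eqref{PL1}. Since $\PP_r\leq\vartheta^{-n}\PP_{\vartheta^jr_*}$ for $\vartheta^{j+1}r_*\leq r\leq\vartheta^jr_*$, we obtain \eqref{growth}.

\medskip\noindent
\textbf{Step 3.} \emph{Conclusion.}

Normalize $\|u\|_{L^1(\Omega)}=1$. Let $h=\sqrt P$, reflected evenly if $\Omega=B_1^+$, and let $h_r(x)$ be its mean over $B_r(x)$. By \eqref{growth} and Proposition~\ref{prop:hess},
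\[
\|h_r\|_{L^p(\Omega_R)}\leq Cr^{-\gamma/2},\qquad\|h_r-h\|_{L^2(\Omega_R)}\leq Cr.
\]
Write $\frac1q=\frac\mu2+\frac{1-\mu}p$ with $\mu\in(0,1]$, and choose $\gamma=\mu$. Interpolation gives $\|h_r-h_{r/2}\|_{L^q(\Omega_R)}\leq Cr^{\mu/2}$. Summing over dyadic $r$, we get $\|h\|_{L^q(\Omega_R)}\leq C$. Since $|\nabla u|\leq Ch$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Near each boundary point, we flatten $\partial\Omega$ by a $C^{1,1}$ diffeomorphism. This preserves $W^{2,n}_{\rm loc}$, the structure \eqref{coeff}, and the existence of a positive supersolution of the linearized equation. After rescaling, (H) holds in $B_1^+$. The result follows from Theorems~\ref{thm:bdy} and~\ref{thm:int} by a finite covering.
\end{proof}

\appendix

\section{An embedding lemma}\label{app}

\begin{lemma}\label{lem:embed}
Let $N>\max\{2\sigma,n\sigma/(1+\sigma)\}$ and $p=2N/(N-2\sigma)$. Let $\Omega$ be $B_1$ or $B_1^+$, and let $h\in L^2(\Omega)$ belong to $W^{1,2}(\Omega_r)$ for all $r<1$. Assume that
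\[
\int_{\Omega'_{1/2}}|\nabla\tilde h|^2\eta^2\leq K\int_{\Omega'}\tilde h^2,\qquad\tilde h:=h(x_0+r\,\cdot),
\]
whenever $\overline{B_r(x_0)}\subset B_1$, in each of the following situations:
\begin{itemize}
\item[(a)] $B_r(x_0)\subset\Omega$, $\Omega'=B_1$, and $\eta$ is any weight \eqref{weight} with $d=n$;
\item[(b)] $\Omega=\Omega'=B_1^+$, $x_0\in\partial^0B_1^+$, and $\eta$ is any weight \eqref{weight} with poles in $\{x_n=0\}$, for one fixed $d\in\{n-1,n\}$.
\end{itemize}

Then $\|h\|_{L^p(\Omega_{1/2})}\leq C\|h\|_{L^2(\Omega)}$, where $C=C(n,\sigma,N,K)$.
\end{lemma}

\begin{proof}
By covering, it suffices to bound each $\tilde h$ in $L^p$ of a fixed neighborhood of $0$ in $\Omega'$. We write $h$ for $\tilde h$ and assume $\|h\|_{L^2(\Omega')}=1$. Let $Q_0\subset\Omega'_{1/2}$ be a cube of side $r_0=r_0(n)$. In case (a) it is centered at $0$, and in case (b) its bottom face is. Let $\mathcal F_j$ consist of the dyadic subcubes of side $r_j=2^{-j}r_0$: all of them in case (a), and those touching $\{x_n=0\}$ in case (b).

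Take $\rho=r_j$, and place a pole of mass $m_Q$ at the center of the bottom face of each $Q\in\mathcal F_j$. Then $\eta^2\geq c\,m_Q^{2\sigma/N}r_j^{-2\sigma}$ on $Q$. The masses are arbitrary subject to $\sum m_Q=1$, and $2\sigma/N+2/p=1$. By duality,
\[
\Big(\sum_{Q\in\mathcal F_j}\|\nabla h\|_{L^2(Q)}^p\Big)^{1/p}\leq Cr_j^\sigma.
\]
Let $H_Q=|Q|^{-1/2}\|h\|_{L^2(Q)}$ and $Y_j=(\sum_{Q\in\mathcal F_j}|Q|H_Q^p)^{1/p}$. If $Q'$ is a child of $Q$, Poincar\'e's inequality gives $H_{Q'}\leq H_Q+Cr_j^{1-n/2}\|\nabla h\|_{L^2(Q)}$. Therefore
\[
Y_{j+1}\leq\omega Y_j+Cr_j^\tau,\qquad\tau:=1+\sigma-\frac n2+\frac np=1+\sigma-\frac{n\sigma}N>0.
\]
Here $\omega=1$ in case (a), while $\omega=2^{-1/p}$ in case (b), where only half of the children are kept.

In case (a) the sequence $Y_j$ is bounded, and Fatou's lemma gives $\|h\|_{L^p(Q_0)}\leq C$.

In case (b) we have $\sum_jY_j\leq C$. For $j\geq1$, consider the strip $Z_j=\frac14Q_0\cap\{r_{j+2}<x_n\leq r_{j+1}\}$. We apply case (a) in balls of radius $r_{j+3}$ centered on a sufficiently fine net of $Z_j$, with spacing comparable to $r_j$. These balls lie in the union of the cubes of $\mathcal F_j$. Each ball meets a bounded number of cubes, and each cube a bounded number of balls. Hence $\|h\|_{L^p(Z_j)}\leq CY_j$, and summing in $j$ bounds $h$ in $L^p(\frac14Q_0)$.
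\end{proof}

\end{document}
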